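\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\dashv$}}{\end{proof}}

\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CX}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
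\newcommand{\fJ}{\mathfrak J}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sub}{\subseteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Imaginaries in algebraically closed valued fields with analytic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the imaginaries of algebraically closed valued fields of residue characteristic $0$ with separated analytic structure. Each of them is coded by finitely many orbits of a groupoid defined by power series of the language.
\end{abstract}

\maketitle

In \cite{HHP1} Halevi, Hasson and Peterzil determined the fields interpretable in $p$-adically closed fields and in their subanalytic expansions, and in \cite{HHP2} they also treated expansions of algebraically closed and real closed valued fields. Their arguments avoid elimination of imaginaries, which was not available in these expansions.

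Pure algebraically closed, real closed and $p$-adically closed valued fields eliminate imaginaries in the geometric sorts (\cite{HHM1}, \cite{Mel}, \cite{HMR}). Haskell, Hrushovski and Macpherson showed in \cite{HHM2} that in all three cases this fails once analytic functions are added: a coset of the graph of the exponential function need not be coded. This left the problem of finding the missing sorts. We solve it for algebraically closed fields of residue characteristic $0$.

Let $\CO$ be the valuation ring and $\mm$ its maximal ideal. A \emph{box} is a finite product of copies of $\CO^\times$, $\CO$ and $\mm$. An \emph{analytic groupoid} has as its objects a closed analytic subset $\CX$ of $\CO^m\times\mm^n$, and as its arrows $D\times\CX$ for a box $D$. Its structure maps are given by power series of the language (Definition \ref{D:groupoid}).

\begin{introtheorem}\label{T:intro}
Let $K$ be an algebraically closed valued field of residue characteristic $0$ with separated analytic structure. Then every imaginary of $K$ is interdefinable with a finite set of orbits of an analytic groupoid.
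\end{introtheorem}

Thus the orbit spaces give weak elimination of imaginaries, and their finite subsets give full elimination. The geometric sorts come from linear actions of triangular groups, and the imaginary of \cite{HHM2} comes from a non-linear action of $(\mm,+)$; see Example \ref{E:examples}.

The proof has three parts. Inside any equivalence class we find, after adding some auxiliary coordinates and parameters, a complete type that is an iterated bundle of balls and annuli (Section 4). Every function on such a bundle that is definable over the base is analytic on all of it (Section 3). Finally, a Noetherianity argument gives finitely many coordinates in which the motions of the bundle are analytic in the base point too (Section 5). These coordinates define the groupoid.

Several ingredients have precedents. Canonical balls inside equivalence classes are chosen in \cite[Section 2]{HHP1} and in Cluckers' appendix to \cite{HMR}. The analysis of a type by a sequence of unary sets comes from \cite{HHM1}. Transitive balls, averaging, and the splitting of finite sets over $\RV$ are tools of Hrushovski and Kazhdan \cite{HK}. We also use the classical Mittag-Leffler decomposition, as in \cite{FvdP} and \cite{CLR}. For imaginaries in other henselian fields, without analytic structure, see \cite{HR} and \cite{Vic}. Our argument uses the residue characteristic in an essential way, and we make no claim about residue characteristic $p$.

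\section{Background and preliminaries}

Throughout, $E$ is a Noetherian ring containing $\mathbb Q$, complete and separated with respect to an ideal $I\neq0$, and
\[
S_{m,n}=E\la X_1,\dots,X_m\ra[[Y_1,\dots,Y_n]].
\]
The field $K$ is an algebraically closed valued field with a separated analytic $E$-structure in the sense of \cite[Definition 2.7]{CLR}. That is, the elements of $S_{m,n}$ are interpreted as functions $\CO^m\times\mm^n\to\CO$, compatibly with the ring operations and with composition, and $I$ is sent into $\mm$. We assume that $E\to\CO$ is injective. The basic example is $E=\mathbb C[[t]]$, with $K$ the completed field of Puiseux series. The language is that of valued fields, with inversion and a symbol for each series.

We may assume that $K$ is sufficiently saturated and homogeneous. We write $k$ for the residue field, $\Gamma$ for the value group and $\rv:K^\times\to\RV=K^\times/(1+\mm)$ for the quotient map. The operators $\acl$ and $\dcl$ are computed in $K^{eq}$, and $\la C\ra$ is the substructure (a subfield) generated by $C\sub K$. Points count as balls. An \emph{annulus} is a set $\{x:v(x)=\gamma\}$ with $\gamma\in\Gamma$.

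\begin{fact}\label{F:basic}
\begin{enumerate}
\item Every substructure $L$ is henselian, $L^{\alg}$ is an elementary substructure of $K$, and every field automorphism of $L^{\alg}$ over $L$ is elementary.
\item Every definable subset of $K$ is a finite Boolean combination of balls.
\end{enumerate}
\end{fact}

Part (1) follows from quantifier elimination (\cite{Lip}, \cite[Theorem 4.5.15]{CL}) and from the unique extension of analytic structures to algebraic extensions \cite[Section 2]{CLR}. For (2) see \cite{LR} and \cite{CKH}. By \cite{Hol}, the balls in (2) can be taken algebraic over any parameters defining the set. It follows from (2) that $k$ is strongly minimal and $\Gamma$ is o-minimal. Since $\mathbb Q\sub E$ and $I\ne0$, every non-empty $A$-definable subset of $k$ or of $\Gamma$ has a point in $\acl(A)$.

\subsection{Analytic functions on boxes}

\begin{fact}[{\cite[2.12 and 2.13]{CLR}}]\label{F:rings}
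Let $x'\in\CO^m$, and let $x''\in\mm^n$ generate the ideal $E[x']\cap\mm$ of $E[x']$. The ring $B=\{f(x',x''):f\in S_{m,n}\}$ depends only on $E[x']$. It is Noetherian, and it is complete and separated with respect to $B\cap\mm$, which is generated by $x''$. Separated power series over $B$ are obtained from those over $E$ by substituting $(x',x'')$, and so define a $B$-analytic structure on $K$.
\end{fact}

We call $B$ the \emph{coefficient ring} generated by $x'$. Let $D$ be a box, with variables $\tau$. A variable is \emph{toric}, \emph{closed} or \emph{open} according as it ranges over $\CO^\times$, $\CO$ or $\mm$. Let $o\in D$ be the point whose toric coordinates are $1$ and whose other coordinates are $0$.

Adjoin to $B[\tau]$ the inverses of the toric variables, and complete at the ideal generated by $B\cap\mm$ and the open variables. We denote the result by $\CA_B(D)$, and its ideal of definition by $\fJ$. This is a complete Noetherian ring, so all its ideals are closed. Its elements are series $\sum f_\alpha\tau^\alpha$, and they define functions $D\to\CO$, which we call \emph{integral}. Series \emph{over $E$} are defined in the same way, using $E$ and $I$.

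A function is \emph{analytic} if it is $\lambda f$ with $\lambda\in K$ and $f\in\CA_B(D)$ for some $B$. It is analytic \emph{over} a substructure $L$ if we can take $\lambda\in L$ and $B\sub L$. If $L\prec K$, then every $L$-definable analytic function is analytic over $L$. A map is analytic if its components are.

\begin{lemma}\label{L:max}
Let $f=\sum f_\alpha\tau^\alpha\in\CA_B(D)$.
\begin{enumerate}
\item $f$ is an $\CA_B(D)$-linear combination of finitely many of the $f_\alpha$. In particular, if $f\ne0$ then it has a coefficient $r$ of least valuation, and $f/r$ is integral.
\item If $r\in K$ and $f(D)\sub r\CO$, then all $f_\alpha$ lie in $r\CO$.
\item If $f(D)\sub\mm$ then $f\in\fJ$. If $f(D)\sub\CO^\times$ and $f(o)=1$, then $f\in\tau^w(1+\fJ)$ for a monomial $\tau^w$ in the toric variables.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $f_\alpha$ generate a finitely generated ideal of $B$, and its extension to $\CA_B(D)$ is closed.

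For (2) and (3), note that $f$ modulo $\fJ$ is a Laurent polynomial $\bar f$ over $k$, which computes the residues of the values of $f$. This gives (3), because $k$ is algebraically closed. If there are no open variables, it also shows, with (1), that the least valuation of a coefficient is attained by a value of $f$. This proves (2) in that case. In general replace each open variable $\tau_i$ by $\epsilon\tau_i$, where $\epsilon\in\mm$ and the new $\tau_i$ is closed. We get $\epsilon^{d}f_\alpha\in r\CO$ for all $\epsilon\in\mm$, where $d$ is the degree of $\tau^\alpha$ in the open variables. Since $\Gamma$ is divisible, $f_\alpha\in r\CO$.
\end{proof}

So an analytic function determines its coefficients, it is integral if it takes values in $\CO$, and analytic maps between boxes can be composed.

\begin{lemma}\label{L:descent}
An analytic function over $L^{\alg}$ is an $L^{\alg}$-linear combination of analytic functions over the substructure $L$.
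\end{lemma}
\begin{proof}
Write it as $\lambda F(\tau,t)$, with $F$ a series over $E$ and $t$ a tuple from $\CO\cap L^{\alg}$. As $L$ is henselian, the minimal polynomial of $t_j$ over $L$ has coefficients in $\CO$, and its non-leading coefficients are in $\mm$ if $t_j\in\mm$. Weierstrass division by these polynomials \cite[Proposition 2.4]{CLR} turns $F(\tau,t)$ into a polynomial in $t$ whose coefficients are analytic over $L$.
\end{proof}

\subsection{Functions of one variable}
Let $\Omega$ be $\CO$ or $\mm$. A \emph{domain} in $\CO$ is a set $U=\CO\setminus\bigcup_{j\le s}(a_j+\mm)$, where the $a_j\in\CO$ have distinct residues. We then put $y_j=1/(x-a_j)$. A domain in $\mm$ is a set $U=\mm\setminus\epsilon\CO$ with $0\neq\epsilon\in\mm$. We then put $s=1$ and $y_1=\epsilon/x$.

A function on $U\times D$ is analytic if it has the form $f(x,y_1,\dots,y_s,\tau)$ with $f$ analytic on $\Omega^{1+s}\times D$. It is \emph{integral} if $f$ can be taken integral, and \emph{small} if $f$ can be taken in $\fJ$.

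\begin{lemma}\label{L:ML}
\begin{enumerate}
\item An analytic function on $U\times D$ can be written as $f_0(x,\tau)+\sum_{j\geq1}f_j(y_j,\tau)$, where the $f_j$ are analytic on $\Omega\times D$ and $f_j(0,\tau)=0$ for $j\ge1$. If the function is integral, so are the $f_j$.
\item Let $\fa$ be a ball containing $0$, let $a_1,\dots,a_s\in\CO$ have distinct residues, and let $f_0,\dots,f_s$ be analytic on $\CO$, with $f_j(0)=0$ for $j\ge1$. If $f_0(x)+\sum_{j\geq 1} f_j(1/(x-a_j))\in\fa$ for all $x\in\CO$ outside finitely many residue classes, then $f_j(\CO)\sub\fa$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Work over a coefficient ring containing the $a_j$ and the $1/(a_i-a_j)$, or containing $\epsilon$. Polynomials in $x,y$ are decomposed by partial fractions, or by the relation $xy_1=\epsilon$. The decomposition is $\fJ$-adically continuous, so it extends to series.

(2) If some $f_j\neq0$, let $r$ have least valuation among the coefficients of all the $f_j$. By uniqueness of partial fractions, the sum divided by $r$ reduces to a non-zero rational function. So the sum takes a value in $\fa$ of valuation $v(r)$, and $f_j(\CO)\sub r\CO\sub\fa$.
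\end{proof}

The next lemma is a form of the description of one-variable terms in \cite{CLR}.

\begin{lemma}\label{L:generic}
Let $M\prec K$ be small, and suppose that $x_0\in\Omega$ lies in no proper $M$-definable subball of $\Omega$. Then every element of $\la M,x_0\ra$ is the value at $x_0$ of an analytic function over $M$ on an $M$-definable domain in $\Omega$. The function can be taken integral if the element is in $\CO$, and small if it is in $\mm$.
\end{lemma}
\begin{proof}
Let $R$ be the ring of values at $x_0$ of such integral functions. Take a non-zero one, $f$, and decompose it by Lemma \ref{L:ML}(1).

Suppose that $\Omega=\CO$. For a suitable $r\in M\cap\CO$, the function $f/r$ is integral and reduces to a non-zero rational function. Remove from the domain the residue classes of its zeros. Then $f/r$ is the sum of a small function and an invertible element of $\CO[x,y]$, both over $M$. So $f(x_0)\in rR^\times$.

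Suppose that $\Omega=\mm$. In each of $f_0$ and $f_1$, split off the terms preceding the first coefficient of least valuation. This writes $f$ as a finite sum of terms $rx^i(1+g)$, with $r\in M$, $g$ small, and distinct $i\in\mathbb Z$. Now $v(x_0)$ is positive and smaller than every positive element of $v(M)$. So the terms have distinct valuations at $x_0$. Moreover, if $v(rx_0^i)>0$ then $rx^i$ is small on a suitable domain: either $i\ge0$ and $r\in\CO$, or $i<0$ and $r=\epsilon^{-i}$ for some $\epsilon\in M\cap\mm$. Factoring out the dominant term gives $f(x_0)\in rx_0^iR^\times$.

In both cases it follows that $R=\CO\cap\operatorname{Frac}(R)$, that the elements of $R\cap\mm$ are values of small functions, and that $\operatorname{Frac}(R)=M\cdot R$. By composition, $R$ is closed under the function symbols. Hence $\operatorname{Frac}(R)=\la M,x_0\ra$.
\end{proof}

\subsection{Analytic groupoids}

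\begin{definition}\label{D:groupoid}
An \emph{analytic groupoid} consists of the zero set $\CX\sub V=\CO^m\times\mm^n$ of an ideal of $S_{m,n}$, a box $D$, and maps
\[
\Phi:D\times V\to V,\qquad \mu:D\times D\times V\to D,\qquad\iota:D\times V\to D
\]
given by series over $E$. We require that $\Phi(D\times\CX)\sub\CX$ and that, for $x\in\CX$,
\begin{align}
&\Phi(o,x)=x,\qquad \Phi(\sigma,\Phi(\tau,x))=\Phi(\mu(\sigma,\tau,x),x),\label{G1}\\
&\mu(o,\tau,x)=\mu(\tau,o,x)=\tau,\qquad \mu(\iota(\tau,x),\tau,x)=o,\label{G2}\\
&\mu(\sigma',\mu(\sigma,\tau,x),x)=\mu(\mu(\sigma',\sigma,\Phi(\tau,x)),\tau,x).\label{G3}
\end{align}
The \emph{orbit} of $x\in\CX$ is $\Phi(D,x)$.
\end{definition}

These axioms say that the pairs $(\tau,x)$, viewed as arrows from $x$ to $\Phi(\tau,x)$, form a groupoid. So the orbits partition $\CX$, and they form an imaginary sort.

\begin{example}\label{E:examples}
The group of invertible upper triangular matrices over $\CO$ is a box. It acts on the right on upper triangular matrices over $\CO$, and the orbits of the non-singular ones are the lattices contained in $\CO^n$. The group $(\mm,+)$ acts on $\CO^2$ by
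\[
\Phi(\tau,(x,y))=\bigl(x/(1+\tau x),\ y\exp\tau\bigr).
\]
In the coordinates $(1/x,y)$, its orbits off the axes are cosets of the graph of $\exp$, as in \cite{HHM2}.
\end{example}

\section{Transitive balls}

In this section and the next, $A=\acl(A)$ is a small subset of $K^{eq}$. A non-empty set is \emph{$A$-transitive} if it is $A$-definable and its elements all have the same type over $A$. By Fact \ref{F:basic}(2), an $A$-definable ball or annulus is $A$-transitive exactly when it properly contains no $A$-definable ball.

\begin{lemma}\label{L:transitive}
Let $b$ be $A$-transitive.
\begin{enumerate}
\item If $x\in b$ then $\acl(Ax)\cap(k\cup\Gamma)\sub A$.
\item If $b$ is a ball or an annulus and $y\in k\cup\Gamma$, then $b$ is $\acl(Ay)$-transitive.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $y\in\acl(Ax)\cap(k\cup\Gamma)$ then $\tp(y/A)$ is isolated, so it has a realization in $A$.

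(2) Let $\theta(x,y)$ be a formula over $A$ and let $x\in b$. The subset of $k$ or $\Gamma$ defined by $\theta(x,\cdot)$ is described by finitely many exceptional points or endpoints. By (1) they lie in $A$. So this subset is $A$-definable, and therefore independent of $x\in b$. Hence all elements of $b$ have the same type over $Ay$. If $b$ properly contained a ball algebraic over $Ay$, the union of its conjugates would be a proper $Ay$-definable subset of $b$.
\end{proof}

We now show that, at the cost of one residue parameter, transitive balls exist.

\begin{lemma}\label{L:find}
Assume that $v(\RV\cap A)=\Gamma\cap A$, and let $Y\sub\CO$ be non-empty and $A$-definable. Then there are $\kappa\in k$ and an $\acl(A\kappa)$-transitive ball $b\sub Y$ such that $\kappa\in\dcl(Ax)$ for all $x\in b$. Moreover, $\acl(A\kappa)\cap\Gamma\sub A$.
\end{lemma}
\begin{proof}
The last assertion holds for every $\kappa\in k$, because a strongly minimal set has no infinite linearly ordered quotient.

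The set $Y$ contains a non-empty set $b_0\setminus(b_1\cup\dots\cup b_s)$, where the $b_i\sub b_0$ are $A$-definable balls. If $b_0$ is $A$-transitive, take $b=b_0$ and $\kappa=0$. Otherwise $b_0$ has a proper $A$-definable subball $b'$. We may assume that $b_0$ is closed, since an open $b_0$ can be replaced by an $A$-definable closed subball strictly containing $b'$ and all the other $b_i$.

Choose $\rho\in\RV\cap A$ whose valuation is the radius of $b_0$. For $\kappa\in k^\times$ let
\[
b_\kappa=\{x:\rv(x-x')=\kappa\rho\text{ for all }x'\in b'\}.
\]
These are the maximal open subballs of $b_0$ that do not contain $b'$. Take $\kappa\notin A$. Then $b_\kappa\sub Y$, and $\kappa$ is definable over $A$ from any point of $b_\kappa$.

If $b_\kappa$ were not $\acl(A\kappa)$-transitive, it would have a proper non-empty $A\kappa$-definable subset. The same formula would define such a subset of $b_{\kappa'}$ for all but finitely many $\kappa'$. The union of these subsets would not be a finite Boolean combination of balls.
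\end{proof}

\section{Analytic functions on towers}

Our aim in this section is to show that on an iterated bundle of transitive balls and annuli, definable functions have no singularities. For $P\sub K^n$, let $P_i$ be its projection to the first $i$ coordinates.

\begin{definition}
A non-empty $A$-definable set $P\sub K^n$ is an \emph{$A$-tower} if for every $i\le n$ and $q\in P_{i-1}$ the fibre of $P_i$ over $q$ is an $\acl(Aq)$-transitive ball or annulus.

A \emph{chart} of $P$ is a bijection $\phi:D\to P$, with $D$ a box, of the following triangular form. There is one variable $\tau_i$ for each $i$ such that the $i$-th fibres are infinite, and
\[
\phi_i(\tau)=c_i(\tau_{<i}),\qquad \phi_i(\tau)=c_i(\tau_{<i})+r_i\tau_i,\qquad\text{or}\qquad\phi_i(\tau)=r_i\tau_i,
\]
according as these fibres are points, infinite balls or annuli. Here $c_i$ is analytic, $r_i\in K^\times$, and $\tau_i$ is closed, open or toric according to the kind of fibre.
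\end{definition}

An $A$-tower is $A$-transitive, and its fibre over $q_1\in P_1$ is an $\acl(Aq_1)$-tower. If $\phi$ is a chart and $\psi:D'\to P$ is analytic, then $\phi^{-1}\circ\psi$ is analytic: solve successively for $\tau_i=(\psi_i-c_i(\tau_{<i}))/r_i$. In particular, two charts differ by an analytic automorphism of $D$.

\begin{proposition}\label{P:analytic}
Let $P\sub K^n$ be an $A$-tower.
\begin{enumerate}
\item $P$ has a chart.
\item Let $\phi:D\to P$ be a chart and let $q\mapsto b(q)$ be an $A$-definable map from $P$ to the set of balls. Then there is an analytic function $c$ on $D$ with $c(\tau)\in b(\phi(\tau))$ for all $\tau\in D$.
\end{enumerate}
In particular, $f\circ\phi$ is analytic for every $A$-definable $f:P\to K$.
\end{proposition}
\begin{proof}
We use induction on $n$, for all $A$; the case $n=0$ is trivial. By transitivity and Lemma \ref{L:transitive}(1), the kind and the size of the last fibre are constant. So (1) follows from (1) and (2) for $P_{n-1}$.

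We turn to (2). For the same reason, the balls $b(q)$ are all cosets of one ball $\fa\ni0$. Call a function $c$ a \emph{centre at} $\tau$ if $c(\tau)\in b(\phi(\tau))$. If $P_1$ is a point we are done by induction. Otherwise write $D=D_1\times D'$, with variables $(x,\tau')$. Let $\Omega=\mm$ if $D_1=\mm$, and $\Omega=\CO$ otherwise.

\begin{claim}
There are a domain $U\sub D_1$ in $\Omega$ and an analytic function $c$ on $U\times D'$ that is a centre at every point of $U\times D'$.
\end{claim}
\begin{claimproof}
Let $M\prec K$ be a small model over which $A$ and $\phi$ are defined. Choose $x_0\in\Omega$ as in Lemma \ref{L:generic}; then $x_0\in D_1$. Put $L=\la M,x_0\ra$. By induction, applied to the fibre of $P$ over $\phi_1(x_0)$, there is an analytic function $f$ on $D'$ with
\[
f(\tau')\in b(\phi(x_0,\tau'))\quad\text{for all }\tau'\in D'.
\]
As $L^{\alg}\prec K$, we can take $f$ over $L^{\alg}$. By Lemma \ref{L:descent}, $f=\sum\lambda_if_i$ with $\lambda_i\in L^{\alg}$ and $f_i$ over $L$. By Fact \ref{F:basic}(1), replacing $(\lambda_i)$ by a Galois conjugate over $L$ preserves the displayed property. So does averaging over the conjugates, because the residue characteristic is $0$. Thus we may take $f$ over $L$.

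Write $f=\lambda F(\tau',t)$, with $F$ a series over $E$ and $\lambda,t$ in $L$. By Lemma \ref{L:generic}, $\lambda$ and $t$ are values at $x_0$ of analytic functions on some $U$, and those giving $t$ can be substituted into $F$. We obtain an analytic $c$ on $U\times D'$, over $M$, with $c(x_0,\cdot)=f$. The set of $x\in U$ such that $c$ is a centre on $\{x\}\times D'$ is $M$-definable and contains $x_0$. So it contains a smaller domain.
\end{claimproof}

Decompose $c=f_0+\sum_j f_j(y_j,\cdot)$ by Lemma \ref{L:ML}(1). If $D_1=\CO^\times$, we may assume that $a_1=0$, and we put $c^+=f_0+f_1(1/x,\cdot)$. Otherwise put $c^+=f_0$. In all cases $c^+$ is analytic on $D$.

For $\pi\in\Aut(K/A)$, the map $\pi(\phi)$ is another chart of $P$. So $\theta=\pi(\phi)^{-1}\circ\phi$ is an analytic automorphism of $D$, and its first component $\theta_1$ is an affine function of $x$. Put $c^\pi=\pi(c)\circ\theta$. Since $b$ is $A$-definable, $c^\pi$ is a centre on $\theta_1^{-1}(\pi U)\times D'$.

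\begin{claim}
The function $c^+$ is a centre at $(x,\tau')$ for all $\tau'\in D'$ and all $x$ outside finitely many proper subballs of $D_1$.
\end{claim}
\begin{claimproof}
Suppose first that $\Omega=\CO$. The set $\phi_1(D_1\setminus U)$ is a finite union of maximal open subballs of $P_1$. By transitivity, each of them has infinite orbit under $\Aut(K/A)$. By Neumann's lemma some $\pi$ moves their union off itself. Then $c^\pi$ is analytic on $U'\times D'$ for a domain $U'\supseteq D_1\setminus U$.

Fix $\tau'$. The difference $c-c^\pi$ takes values in $\fa$ on $U\cap U'$. For $a_j\in D_1$, its term at $a_j$ in the decomposition of Lemma \ref{L:ML}(1) is $f_j(y_j,\tau')$, because $c^\pi$ has no term there. By Lemma \ref{L:ML}(2) this term takes values in $\fa$. Hence $c-c^+$ takes values in $\fa$ on $U\times D'$.

Now suppose that $U=\mm\setminus\epsilon\CO$. Choose $a\in\mm$ with $v(a)<v(\epsilon)$. By Lemma \ref{L:transitive}(2), some $\pi$ fixes $A$ and $v(\epsilon)$ and sends $\phi_1(0)$ to $\phi_1(a)$. Then $\theta_1(x)$ is a unit multiple of $x-a$. So $c^\pi$ is an analytic function of $x-a$, $\epsilon/(x-a)$ and $\tau'$.

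Fix $\tau'$ and substitute $x=az$. For $z\in\CO$ of residue different from $0$ and $1$ we get
\[
c-c^\pi=g_0(z)+f_1\bigl((\epsilon/a)z^{-1},\tau'\bigr)+g_1\bigl((z-1)^{-1}\bigr)\in\fa,
\]
with $g_0,g_1$ analytic on $\CO$ and $g_1(0)=0$. By Lemma \ref{L:ML}(2), $f_1(y,\tau')\in\fa$ for all $y\in(\epsilon/a)\CO$. Thus $c-c^+\in\fa$ whenever $v(x)\le v(a)$.
\end{claimproof}

Now let $\pi\in\Aut(K/A)$ be arbitrary. By the last claim, the analytic function $c^+-(c^+)^\pi$ takes values in $\fa$ when $x$ is outside finitely many proper subballs of $D_1$. By Lemma \ref{L:ML}(2) it takes values in $\fa$ everywhere. (If $D_1=\mm$, apply that lemma on all sufficiently large closed subballs of $\mm$.) So $c^+$ and $(c^+)^\pi$ are centres at the same points. This says that the non-empty definable set
\[
\{\phi(\tau):c^+\text{ is a centre at }\tau\}
\]
is invariant under $\Aut(K/A)$. By transitivity it is all of $P$.
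\end{proof}

\section{A tower inside an equivalence class}

From now on $e$ is a fixed imaginary. Since $K$ embeds definably in $\CO^2$, we may assume that $e$ is the class of a tuple from $\CO^n$ under a $\emptyset$-definable equivalence relation.

The hypothesis of Lemma \ref{L:find} may fail over $\acl(e)$. To secure it we add a family $(u_\gamma)_{\gamma\in\Lambda}$ of non-zero elements of $\mm$, indexed by a well-ordered set, with compatible roots $u_\gamma^{1/m}$. We write $u$ for the tuple of all these roots. A \emph{level} is a pair $\nu=(\Lambda_0,m)$ with $\Lambda_0\sub\Lambda$ finite and $m\ge1$, and $u_\nu=(u_\gamma^{1/m})_{\gamma\in\Lambda_0}$. Levels are directed by inclusion and divisibility.

\begin{proposition}\label{P:tower}
There are such a tuple $u$, a tuple $a$ in the class $e$, and a finite tuple $\kappa$ from $k$, with the following properties. Put $A=\acl(e\kappa)$ and $L=\la u,a\ra^{\alg}$.
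\begin{enumerate}
\item $A\sub\dcl(L)$ and $L\sub\dcl(A,u,a)$.
\item $\acl(L)\cap(k\cup\Gamma)\sub A$.
\item For all sufficiently large $\nu$, the set $P_\nu$ of realizations of $\tp(u_\nu,a/A)$ is an $A$-tower. The fibres for $u_\nu$ are annuli, and those for $a$ are balls.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma_0=\acl(e)\cap\Gamma$, and run through its positive elements in some well-order. Suppose we have reached $\gamma$, and let $u_{<\gamma}$ be the elements chosen so far. If the annulus of valuation $\gamma$ is $\acl(e,u_{<\gamma})$-transitive, put $\gamma$ in $\Lambda$ and choose $u_\gamma$ in it. Otherwise the annulus contains an $\acl(e,u_{<\gamma})$-definable ball, which gives an element of $\RV\cap\acl(e,u_{<\gamma})$ of valuation $\gamma$. For $\gamma\in\Lambda$ the annulus of valuation $\gamma/m$ is transitive as well, since an element of $\RV$ of valuation $\gamma/m$ would give one of valuation $\gamma$. By Lemma \ref{L:transitive}(1), $\acl(e,u)\cap\Gamma=\Gamma_0$. By construction, every element of $\Gamma_0$ is the valuation of an element of $\RV\cap\acl(e,u)$.

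Next choose $\kappa_i$ and $a_i$ for $i=1,\dots,n$. Apply Lemma \ref{L:find} over $\acl(e,\kappa_{<i},u,a_{<i})$ to the set of $y$ such that $(a_{<i},y)$ extends to a tuple in the class $e$. This gives $\kappa_i$ and a transitive ball $b_i$, and we take $a_i\in b_i$. No new elements of $\Gamma$ become algebraic, so the lemma applies again at the next step.

By Lemma \ref{L:transitive}(2), all the chosen annuli and balls remain transitive when the whole of $\kappa$ is added to their bases. We have $e\in\dcl(a)$, and so $\kappa\in\acl(u,a)$ by Lemma \ref{L:find}. As $L\prec K$, this gives $A\sub\dcl(L)$. Then (2) follows from Lemma \ref{L:transitive}(1). Also, the realizations of $\tp(u_\nu/A)$ form an $A$-tower $T_\nu$, which is a product of annuli.

\begin{claim}
$\acl(L)\cap\RV\sub\dcl(A,u)$.
\end{claim}
\begin{claimproof}
By (2), any element of $\acl(L)\cap\RV$ is a multiple, by an element of $k\cap A$, of some $\rho\in\RV\cap\acl(A,u)$. The conjugates of $\rho$ over $A,u$ are also such multiples of $\rho$. Taking their product, we see that $\rho^d\in\dcl(A,u)$ for some $d\geq1$.

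Write $\rho^d=f(u_\nu)$, with $f:T_\nu\to\RV$ definable over $A$. Elements of $\RV$ are balls, so Proposition \ref{P:analytic} gives $f=\rv(c)$ for a function $c$ that is analytic in a chart. The valuation of $c$ is constant. By Lemma \ref{L:max}(3), $f(y)=\rho_0\rv(y^w)$ for some monomial $y^w$ and some $\rho_0\in\RV$, and necessarily $\rho_0\in A$. Hence $\rho/\rv(u_\nu^{w/d})$ is a $d$-th root of $\rho_0$, and lies in $A$.
\end{claimproof}

\begin{claim}
Let $C=\dcl(A,u,a_{<i})$, where $i\le n+1$. Every ball algebraic over $C$ is in $C$.
\end{claim}
\begin{claimproof}
The conjugates of the ball over $C$ are pairwise disjoint. For each conjugate $b$, consider the finite set
\[
\Delta(b)=\{\rv(y-y'):y\in b,\ y'\text{ in a conjugate other than }b\}.
\]
Its elements are in $C$ by the previous claim, so $\Delta(b)$ is the same for all $b$.

Suppose there are at least two conjugates, and consider the smallest closed ball containing them all. Its maximal open subballs form an affine line over $k$. Those that meet a conjugate form a finite subset $R$, with $|R|\geq2$. If $b$ lies in $r\in R$, the elements of least valuation in $\Delta(b)$ are the differences $r-r'$, for $r'\in R\setminus\{r\}$. So $r-R$ does not depend on $r\in R$, and $R$ is invariant under a non-zero translation. This is impossible in characteristic $0$.
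\end{claimproof}

Applied to points, the last claim gives $L\sub\dcl(A,u,a)$. Applied to $b_i$, it shows that $b_i$ is definable over $A,u_\nu,a_{<i}$ for large $\nu$. Since $b_i$ is transitive over $\acl(A,u,a_{<i})$, it is the fibre of the projection of $P_\nu$ over $(u_\nu,a_{<i})$. This proves (3).
\end{proof}

\section{The groupoid}

We keep the notation of Proposition \ref{P:tower}. Fix a level $\nu_0$ as in (3), and a chart of $P_{\nu_0}$. As $L\prec K$ and $A\sub\dcl(L)$, we can take the chart over $L$. We can also arrange that it sends $o$ to $(u_{\nu_0},a)$, by translating the functions $c_i$ and rescaling the toric variables. It then has the form
\[
(\lambda,\tau')\longmapsto(\lambda u_{\nu_0},\ \phi'(\lambda,\tau')),
\]
where $\lambda$ is the tuple of toric variables. For $\nu\geq\nu_0$, composing $\phi'$ with the monomial map that expresses $u_{\nu_0}$ in terms of $u_\nu$ gives a chart $D_\nu\to P_\nu$ of the same form.

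It is convenient to pass to the inverse limit. We get a bijection $\phi:D\to P$, where $D=\varprojlim D_\nu$ and $P$ is the set of realizations of $\tp(u,a/A)$. Put $\CA_B(D)=\bigcup_\nu\CA_B(D_\nu)$, and similarly for $D\times D$. Thus toric variables may now have rational exponents, but each analytic function comes from a single level. The boxes $D_\nu$ all have the same finitely many non-toric variables.

For $\tau\in D$, the $A$-elementary map $(u,a)\mapsto\phi(\tau)$ extends uniquely to an $A$-elementary map $\pi_\tau:L\to K$, by Proposition \ref{P:tower}(1). For $z\in L$ put
\[
z^*(\tau)=\pi_\tau(z).
\]
Then $z^*=f\circ\phi$, where $f$ is an $A$-definable function on some $P_\nu$. So $z^*$ is analytic by Proposition \ref{P:analytic}. Being $L$-definable, it is analytic over $L$. We have $z^*(o)=z$. By Proposition \ref{P:tower}(2), $z^*(\tau)$ has the same valuation as $z$, and the same residue if $z\in\CO$.

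Let $\phi_\tau:D\to P$ be the result of applying $\pi_\tau$ to the coefficients of $\phi$. It is another chart, with $\phi_\tau(o)=\phi(\tau)$. Define
\[
\mu(\sigma,\tau)=\phi^{-1}(\phi_\tau(\sigma)),\qquad\iota(\tau)=\phi_\tau^{-1}(\phi(o)).
\]
The toric parts of these maps are $\sigma\tau$ and $\tau^{-1}$. The remaining components are analytic over $L$. Indeed, $\phi$ is given by series over $E$ in finitely many parameters $t\in L$, and $\phi_\tau$ is given by the same series in the analytic functions $t^*(\tau)$. We then solve the triangular systems, noting that $1/r_i^*=(1/r_i)^*$ is analytic.

Applying $\pi_\tau$ to the coefficients of $z^*=f\circ\phi$ gives $f\circ\phi_\tau$. That is,
\begin{equation}\label{E:coaction}
\bigl(\pi_\tau(z^*)\bigr)(\sigma)=z^*(\mu(\sigma,\tau)).
\end{equation}

The coefficients of $z^*$ are new elements of $L$, whose own functions have further coefficients. The main point is that this process can be closed off in a single coefficient ring.

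\begin{proposition}\label{P:invariant}
There is a coefficient ring $B\sub L$ containing $a$ such that $z^*\in\CA_B(D)$ for all $z\in B$, and such that the non-toric components of $\mu$ and $\iota$ have coefficients in $B$ and lie in $\CA_B(D\times D)$ and $\CA_B(D)$.
\end{proposition}
\begin{proof}
Consider finite sequences $z_1,\dots,z_N$ of non-zero elements of $L\cap\CO$ in which each $z_l$ is one of the following:
\begin{enumerate}
\item[(a)] a coordinate of $a$ or of $u$;
\item[(b)] the value of a series in some $S_{m,m'}$ at earlier terms;
\item[(c)] a root of a monic polynomial $Q$, whose lower coefficients are earlier terms or $0$, with $Q'(z_l)\in\CO^\times$;
\item[(d)] a quotient of two earlier terms;
\item[(e)] an $m$-th root of an earlier term.
\end{enumerate}
The elements occurring in such sequences, together with $0$, form the valuation ring of a substructure containing $u$ and $a$. This substructure is henselian, its residue field is algebraically closed of characteristic $0$, and its value group is divisible. So it is algebraically closed, and equals $L$.

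We may therefore fix such a sequence for which the coefficient ring $B_0$ that it generates has the following properties. It contains $a$, and in case (c) it contains $1/Q'(z_l)$. The functions $a_i^*$ and the non-toric components of $\iota$ lie in $\CA_{B_0}(D)$, and those of $\mu$ lie in $\CA_{B_0}(D\times D)$.

Put $h_l=z_l^*/z_l$. This function takes values in $\CO^\times$, and $h_l(o)=1$. By Lemma \ref{L:max}, its coefficients lie in $L\cap\CO$, and it is a unit in any ring $\CA_B(D)$ that contains it.

\begin{claim}
There are coefficient rings $B_0\sub B_1\sub\dots\sub B_N$ such that $h_l\in\CA_{B_l}(D)$, and $B_l$ is generated by the generators of $B_{l-1}$ together with finitely many coefficients of $h_l$.
\end{claim}
\begin{claimproof}
Suppose that $B_{l-1}$ has been found, and write $\CA=\CA_{B_{l-1}}(D)$. For $j<l$ both $h_j$ and $z_j^*=z_jh_j$ lie in $\CA$.

In case (d), $h_l=h_i/h_j\in\CA$ for some $i,j<l$. In case (e), $h_l^m\in\CA$. By Lemma \ref{L:max}(3), $h_l=\tau^wg$ with $g$ taking values in $1+\mm$. Then $g^m$ lies in $1+\fJ\sub\CA$, and the binomial series shows that $g\in\CA$. In these two cases take $B_l=B_{l-1}$.

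In the other cases we first show that $z_l^*\in\CA$. In case (a) this holds by the choice of $B_0$, or because $z_l^*$ is $z_l$ times a monomial. In case (b) it follows by composition, since $z_j^*\in\fJ$ whenever $z_j\in\mm$.

In case (c), let $Q^*$ be obtained from $Q$ by replacing each coefficient $z_j$ by $z_j^*$. Then $Q^*\equiv Q$ modulo $\fJ$, by Lemma \ref{L:max}(3). Hensel's lemma, in the complete ring $\CA_{B_{l-1}}(D_\nu)$ for large $\nu$, gives a root $\zeta\in z_l+\fJ$ of $Q^*$. For each $\tau$, both $\zeta(\tau)$ and $z_l^*(\tau)$ are roots of $\pi_\tau(Q)$ lifting the same simple residual root. So $z_l^*=\zeta\in\CA$.

By Lemma \ref{L:max}(1), $z_l^*=\sum_i c_ig_i$ for finitely many coefficients $c_i$ of $z_l^*$ and some $g_i\in\CA$. The $c_i/z_l$ are coefficients of $h_l$. Adjoining them gives $B_l$, and $h_l=\sum_i(c_i/z_l)g_i\in\CA_{B_l}(D)$.
\end{claimproof}

Let $B=B_N$. By composition, it suffices to show that $z^*\in\CA_B(D)$ for each generator $z$ of $B$. For $z=z_l$ we have $z^*=z_lh_l$. Any other generator $z$ is the coefficient of some $\sigma^\alpha$ in some $h_l(\sigma)$. By \eqref{E:coaction},
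\[
\bigl(\pi_\tau(h_l)\bigr)(\sigma)=\frac{z_l^*(\mu(\sigma,\tau))}{z_l^*(\tau)}=\frac{h_l(\mu(\sigma,\tau))}{h_l(\tau)}.
\]
The right hand side lies in $\CA_B(D\times D)$, because $h_l$ is a unit of $\CA_B(D)$ and $B\supseteq B_0$. Its coefficient of $\sigma^\alpha$ is $z^*(\tau)$, which therefore lies in $\CA_B(D)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{T:main}
For every imaginary $e$ there are an analytic groupoid and an orbit $\ell$ of it such that $\ell\in\acl(e)$ and $e\in\dcl(\ell)$.
\end{theorem}
\begin{proof}
Let $B$ be as in Proposition \ref{P:invariant}. Choose a level $\nu\geq\nu_0$ at which $\mu$, $\iota$ and the functions $z^*$, for $z$ a generator of $B$, are all defined. Add $u_\nu$ to the generators. Since $u_\nu^*=\lambda u_\nu$, we now have $z^*\in\CA_B(D_\nu)$ for all $z\in B$.

Let $x=(x',x'')\in V=\CO^m\times\mm^{m'}$ present $B$ as in Fact \ref{F:rings}, with $x'$ beginning with $a$ and $u_\nu$. By that fact, there are tuples of series over $E$ such that
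\[
x^*(\tau)=\Phi(\tau,x),\qquad\mu(\sigma,\tau)=\mu(\sigma,\tau,x),\qquad\iota(\tau)=\iota(\tau,x).
\]
The components with values in $\mm$ lie in $\fJ$, which is generated by $x''$ and the open variables. So we can lift them to series in the ideal generated by the open variables, including those of $V$. We keep $\sigma\tau$ and $\tau^{-1}$ as the toric parts. Then $\Phi$, $\mu$ and $\iota$ map into $V$, $D_\nu$ and $D_\nu$, as Definition \ref{D:groupoid} requires.

Let $\mathfrak p\sub S_{m,m'}$ be the ideal of series vanishing at $x$, and let $\CX$ be its zero set. Suppose that $G(\tau,X)$ is a series over $E$, with $\tau$ ranging over any box, and that $G(\tau,x)=0$ for all $\tau$. Then its coefficients with respect to $\tau$ lie in $\mathfrak p$. As ideals are closed, $G$ lies in the ideal generated by $\mathfrak p$, and so vanishes at every point of $\CX$. It is therefore enough to check the requirements of Definition \ref{D:groupoid} at the point $x$.

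The set $\ell_0=\Phi(D_\nu,x)$ is the set of realizations of $\tp(x/A)$, so it is contained in $\CX$. Equation \eqref{E:coaction} gives \eqref{G1} at $x$, and hence at every point of $\ell_0$. The identities \eqref{G2} hold by the definitions of $\mu$ and $\iota$. By \eqref{G1}, the two sides of \eqref{G3} have the same image under $\Phi(\cdot,x)$. This map is injective, because $x$ includes $u_\nu$ and $a$. So \eqref{G3} holds, and we have an analytic groupoid with $\ell_0$ as an orbit.

The orbit $\ell_0$ is $A$-invariant, so $\ell_0\in\acl(e\kappa)$. Its projection to the first $n$ coordinates is contained in the class $e$. It remains to remove $\kappa$. Choose a formula $\theta(y,\kappa)$ over $e$, satisfied by $\ell_0$, with exactly $d<\infty$ solutions, all of them orbits that project into the class $e$. The set of tuples $\kappa'$ from $k$ for which $\theta(y,\kappa')$ has these last two properties is non-empty and $e$-definable. So it has a point $\kappa'$ in $\acl(e)$. Any solution $\ell$ of $\theta(y,\kappa')$ lies in $\acl(e)$, and satisfies $e\in\dcl(\ell)$.
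\end{proof}

The finite set of conjugates of $\ell$ over $e$ is definable over $e$, and each of its members determines $e$ by projection. It is thus interdefinable with $e$, which proves Theorem \ref{T:intro}. By compactness we obtain the following uniform statement, valid in every model, and in particular in the completed field of Puiseux series.

\begin{corollary}
Let $\sim$ be a definable equivalence relation on a definable set $Y\sub K^n$. Then $Y/{\sim}$ can be partitioned into finitely many definable sets, each of which admits a definable injection into the set of $d$-element sets of orbits of an analytic groupoid, for some $d$.
\end{corollary}

\end{document}
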